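# Uniruled moduli spaces of polarised K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the moduli space $\mathcal F_{2d}$ of polarised K3 surfaces of degree $2d$ has Kodaira dimension $-\infty$ if and only if $d\le 39$ or $d\in\{41,44,45,47\}$, and that it is then uniruled. The proof uses pencils of K3 surfaces on Fano threefolds to force zeros of pluricanonical forms along Noether–Lefschetz loci. The hardest cases, $d=44,45,47$, rely on loci of codimension two.

## 1 Introduction

Let $\mathcal F_{2d}$ be the moduli space of complex K3 surfaces with a primitive nef class of square $2d>0$. It is the 19-dimensional arithmetic quotient associated to the lattice
$$L_{2d}=\langle-2d\rangle\oplus U^{\oplus2}\oplus E_8(-1)^{\oplus2}.$$

Gritsenko, Hulek and Sankaran [10] proved that $\kappa(\mathcal F_{2d})\ge0$ for all $d\ge40$ other than $41,44,45,47$. In the other direction, $\mathcal F_{2d}$ is unirational for $d\le12$ and $d\in\{15,17,19\}$, by classical constructions and the work of Mukai (see the references in [21]). Farkas and Verra [7] treat $d=13,21$, Meng [19] treats $d=20$, and a preprint of Karzhemanov [12] treats $d=32$.

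Peterson [21, theorem 3.21] computed the degree of the canonical class from an Eisenstein series and deduced that $\kappa(\mathcal F_{2d})=-\infty$ for $d\le15$. This argument became a uniruledness criterion in [1]. For the other degrees left open by [10], Peterson reached the same conclusion assuming that a specific list of Noether–Lefschetz divisors generates the effective cone [21, theorem 3.23]. We remove this assumption, and so obtain the full range.

**Theorem** (4.6). *The following are equivalent:*

1. *$\mathcal F_{2d}$ is uniruled;*
2. *$\kappa(\mathcal F_{2d})=-\infty$;*
3. *$d\le39$ or $d\in\{41,44,45,47\}$.*

The main point is the treatment of the three highest degrees.

**Theorem** (4.5). *The moduli spaces $\mathcal F_{88}$, $\mathcal F_{90}$ and $\mathcal F_{94}$ are uniruled.*

Peterson's argument compares the weight of a modular form with the degree of the zeros that it must have along the branch divisor. We find further forced zeros. An anticanonical pencil on a Fano threefold with reducible base curve gives a rational curve in a Noether–Lefschetz locus. If such curves cover the locus, forms of low weight vanish on it (section 3). We then compare degrees on $\mathcal F_{2d}$ and on some of its Noether–Lefschetz divisors (section 4).

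A relation between projective models and weights of modular forms was observed by Ma [17]. The loci of codimension two that we use are moduli spaces of elliptic K3 surfaces, of the kind studied in [8]. We do not determine the Kodaira dimension in the cases where it is non-negative.

## 2 Background and definitions

Let $N$ be an even lattice of signature $(1,\rho-1)$ with $\rho\le4$, primitively embedded in the K3 lattice. Let $T=N^\perp$ and $D_T=T^\vee/T$. By [20], $T$ depends only on the genus of $N$, and $\mathrm O^+(T)\to\mathrm O(D_T)$ is surjective. Write $\tilde{\mathrm O}^+(T)$ for the kernel, $\mathcal D_T$ for the period domain and
$$\mathcal F_N=\tilde{\mathrm O}^+(T)\backslash\mathcal D_T,\qquad n=\dim\mathcal F_N=20-\rho .$$
A *model* of $\mathcal F_N$ is a projective resolution of its Baily–Borel compactification. The Hodge class $\lambda$ is nef and big on every model. A *root* of $T$ is a vector of square $-2$.

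### 2.1 Heegner divisors and their degrees

**Definition 2.1.** For $\gamma\in D_T$ and positive $t\in\mathbb Z-\gamma^2/2$, let $P(\gamma,t)$ be the sum of the hyperplanes $u^\perp\subset\mathcal D_T$ over all primitive $u\in T^\vee$ of class $\gamma$ with $u^2=-2t$.

Each hyperplane occurs twice if $\gamma=-\gamma$, and once otherwise. The *degree* of an invariant divisor on $\mathcal D_T$ is the volume of its quotient, normalised so that the divisor of a modular form of weight $k$ has degree $k$.

**Lemma 2.2.** *We have $\deg P(\gamma,t)\ge c_\rho\,t^{n/2}/\sqrt{|D_T|}$, where $c_1=211$, $c_2=263$ and $c_3=c_4=300$.*

*Proof.* Put $w=1+n/2$. If we also allow imprimitive $u$, the degree is minus a coefficient of the Eisenstein series of weight $w$ [14]. By [6] it equals
$$\frac{(2\pi)^w\,t^{w-1}}{\Gamma(w)\sqrt{|D_T|}}\;\sum_{c\ge1}c^{-2w}\sum_{a\in(\mathbb Z/c)^\times}\ \sum_{x\in T/cT}e^{2\pi i a((x+\gamma)^2/2+t)/c}.$$
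The radical of the bilinear form modulo $c$ has at most $c^\rho$ elements, so the innermost sum has absolute value at most $c^{w+\rho/2}$. The sum over $c$ therefore differs from $1$ by at most $\sum_{c\ge2}\varphi(c)c^{\rho-11}$. This is less than $0.0021$ for $\rho\le2$, and less than $0.01$ for $\rho\le4$.

Imprimitive vectors contribute at most $1.01\sum_{r\ge2}r^{\rho-n}<0.0003$ times the factor in front. Finally, $(2\pi)^w/\Gamma(w)$ exceeds $212.1$, $264.2$, $320$, $378$ for $\rho=1,2,3,4$. □

### 2.2 Admissible modular forms

**Definition 2.3.** Let $m>0$ be even. A nonzero holomorphic modular form $F$ of weight $k$ for $\tilde{\mathrm O}^+(T)$ is *admissible* of order $m$ if:

(i) $F$ vanishes to order at least $m$ along $r^\perp$ for every root $r$;

(ii) for every primitive isotropic $z\in T$, each exponent $l$ in the Fourier expansion of $F$ at $z$ satisfies $(l,y)\ge m$ for all nonzero $y\in z^\perp/\mathbb Zz$ in the closed positive cone.

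The *slope* of $F$ is $k/m$. Its *relative order* along a divisor is its vanishing order divided by $m$.

**Lemma 2.4.** *Let $F$ be admissible of slope $s$, with relative order $o$ along a rational hyperplane $u^\perp$. Then the quasi-pullback $\bigl(F/(u,\cdot)^{mo}\bigr)|_{u^\perp}$ is an admissible form for $T\cap u^\perp$, of slope $s+o$.*

*Proof.* Stable isometries of $T'=T\cap u^\perp$ extend to stable isometries of $T$ fixing $u$. So the quasi-pullback is modular of weight $k+mo$, and it clearly satisfies (i). In the tube domain of $z\in T'$ it is, up to a constant, the restriction of a normal derivative of $F$. Its Fourier exponents are therefore restrictions of those of $F$, which gives (ii). □

**Lemma 2.5.** *If $\mathcal F_{2d}$ is not uniruled, then $L_{2d}$ has admissible forms of every rational slope $s>19$.*

*Proof.* On a model $Y$, the class $K_Y$ is pseudo-effective by [5], so $K_Y+(s-19)\lambda$ is big. A section of a sufficiently divisible multiple pulls back to $F\,(dZ)^{m}$, where $dZ$ is the flat volume form of the tube domain and $F$ has weight $sm$.

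The quotient map is ramified along the root hyperplanes, which gives (i). A primitive $y$ as in (ii) defines a boundary divisor in a toroidal partial compactification. Along it $dZ$ has a simple pole and $F$ has order $\min(l,y)$. The pullback of our section is regular there, which gives (ii). □

**Lemma 2.6.** *Let $\rho\in\{2,3\}$ and suppose that $D_T$ is not a 2-group. If $T$ has an admissible form of slope $s\le30$, then $K_Y+(s-n)\lambda$ is $\mathbb Q$-effective on some model $Y$.*

*Proof.* Since $n\ge9$, there is a toroidal compactification of $\mathcal F_N$ with canonical singularities ([10, theorem 2.1] and [15, appendix]). It suffices to check that $F\,(dZ)^m$ is regular on it in codimension one.

The translation lattice at $z$ is $z^\perp/\mathbb Zz$. A unipotent isometry cannot act as $-1$ on the odd part of $D_T$. So there are no irregular cusps, and no branching along the boundary [16]. Thus (ii) gives regularity along the boundary.

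The interior branch divisors come from reflections $\sigma_u$ such that $\sigma_u$ or $-\sigma_u$ is stable. We need relative order $o\ge1$ along them. If $\sigma_u$ is stable, then $u$ is proportional to a root and (i) applies.

If $-\sigma_u$ is stable, it extends to an involution of the K3 lattice with anti-invariant lattice $T'=T\cap u^\perp$. So $T'$ is 2-elementary and $|D_{T'}|\le16$. By lemma 2.2, its root hyperplanes have total degree at least $300/8$. Lemma 2.4 then gives $s+o>37$, so $o>1$. □

## 3 Pencils of K3 surfaces on Fano threefolds

### 3.1 A bound for the slope

**Proposition 3.1.** *Let $N$ be as in lemma 2.6. Suppose that the very general K3 surface $S$ with Picard lattice $N$ is an anticanonical divisor in a smooth Fano threefold $V$, and that:*

(a) *$-K_V|_S=C_1+\dots+C_\rho$ for effective classes $C_i$ with $C_i^2\ge-2$ that span $N\otimes\mathbb Q$;*

(b) *the Kodaira–Spencer map $H^0(S,-K_V)\to H^1(S,T_S)$ is injective on the span of the equations of the curves in $|C_1|+\dots+|C_\rho|$.*

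*Put $g=\sum(C_i^2/2+1)$. Then every admissible form for $T$ has slope at least $n+g+2$, provided that this number is at most $30$.*

*Proof.* Suppose that there is an admissible form of slope $s\le30$, and let $Y$ be given by lemma 2.6.

Every curve in $|C_1|+\dots+|C_\rho|$ is the base curve of a pencil in $|-K_V|$ through $S$. All members of the pencil contain the $\rho$ chosen parts of the base curve. Hence $N$ stays algebraic and is monodromy invariant, and the pencil defines a map $f:\mathbb P^1\to Y$ with $f(0)=[S]$.

We have $\sum\dim|C_i|\ge g$. By (b) and local Torelli, the tangent directions of these maps at $0$ sweep out a set of dimension at least $g$. Including reparametrisations, we get a family of pointed maps of dimension at least $g+2$. Rational curves through a very general point are free [13, II.3]. So a general $f$ in the family satisfies
$$-\deg f^*K_Y=h^0(f^*T_Y(-1))\ge g+2 .$$

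We claim that $\deg f^*\lambda\le1$. The residue 2-forms $\omega_t$ on the members of the pencil give local frames of $\mathcal O_{\mathbb P^1}(1)$. Their Hodge norms are locally bounded below, because the differentials of the defining equations are bounded and the members have constant volume. A local generator of a power $f^*\lambda^{a}$ has Hodge norm of at most logarithmic growth. It is therefore a holomorphic multiple of $\omega_t^a$, also at the singular members. This gives a nonzero map $f^*\lambda^a\to\mathcal O(a)$ and proves the claim.

The very general point $[S]$ avoids an effective divisor in the class $K_Y+(s-n)\lambda$. Hence $0\le-(g+2)+\max(s-n,0)$. □

For the threefolds below we have $H^1(T_V(-S))=H^1(\Omega^2_V)=0$. The kernel of the Kodaira–Spencer map is then the image of $H^0(V,T_V)$.

### 3.2 Picard rank 3: the quadric

Put $\sigma_{121}=\sigma_{109}=20$ and $\sigma_{99}=21$.

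**Theorem 3.2.** *Let $j\in\{121,109,99\}$ and $N=U\oplus\langle-2j\rangle$. Every admissible form for $N^\perp$ has slope at least $\sigma_j$.*

*Proof.* Consider the lattices with basis $H,C_1,C_2$ and Gram matrix
$$\begin{pmatrix}6&a&7\\a&-2&b\\7&b&0\end{pmatrix},\qquad(a,b)=(5,9),\ (4,6),\ (5,10).$$
The determinants are $242$, $218$, $198$. The isotropic vector $C_2$ has divisibility $1$, so these are the three lattices $N$. The class $C_3=3H-C_1-C_2$ has positive degree and square $-2$, $-2$, $0$ respectively. Thus $g=1,1,2$ and $n+g+2=\sigma_j$.

For a class $D=xC_1+yC_2+zH$ we have
$$(D\cdot H)^2-6D^2=(a^2+12)x^2+2(7a-6b)xy+49y^2 .$$
The minima of these binary forms are $37$, $28$, $36$. So no nonzero class has $D^2\ge-2$ and $|D\cdot H|\le3$.

Let $S$ have Picard lattice $N$, with $H$ nef. By [22], $H$ embeds $S$ in $\mathbb P^4$ as a cubic section of a quadric $Q$. The quadric is smooth, since $S$ contains no plane cubic. Condition (a) holds by Riemann–Roch. Moreover $C_1$ is a smooth rational curve, since $S$ has no curves of degree at most $3$.

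It remains to check (b). Let $\xi\in H^0(T_Q)=\mathfrak{so}_5$, and suppose that its image in $H^0(S,3H)$ vanishes on $C_1$. Then $\xi$ is tangent to $S$ along $C_1$. The normal bundle of $C_1$ in $S$ is negative, so $\xi$ is tangent to $C_1$. We show that this forces $\xi=0$ for general $S$.

The surfaces $S\subset Q$ depend on $17+10$ parameters. By Castelnuovo's regularity bound, $C_1$ imposes $3a+1$ conditions on $|\mathcal O_Q(3)|=\mathbb P^{29}$. So the curves $C_1$ depend on at least $27-(28-3a)\ge11$ parameters.

On the other hand, a nonzero $\xi$ does not vanish on an irreducible curve of degree at least $4$. It is therefore tangent to at most a 2-dimensional family of such curves. A very general $\xi$ is tangent to none, because it generates a maximal torus, whose invariant curves are lines and conics. So the curves tangent to some $\xi\ne0$ depend on at most $8+2$ parameters. This proves (b), and proposition 3.1 applies. □

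### 3.3 Picard rank 2: the threefold $V_{22}$

Let $N_\Delta$ be the lattice of discriminant $\Delta$ with basis $A,C$, where $A^2=22$ and the other products are as in table 1.

Table 1: The lattices $N_\Delta$.

| $\Delta$ | 165 | 144 | 125 | 108 | 121 | 100 |
|---|---|---|---|---|---|---|
| $A\cdot C$ | 11 | 10 | 9 | 8 | 11 | 10 |
| $C^2$ | $-2$ | $-2$ | $-2$ | $-2$ | 0 | 0 |
| $\sigma(\Delta)$ | 20 | 21 | 22 | 23 | 22 | 23 |

A stronger version of the next lemma, based on work of Mukai, is stated in [9]. We give a direct proof of what we need.

**Lemma 3.3.** *For $\Delta$ in table 1, the very general $(S,A)$ with Picard lattice $N_\Delta$ is an anticanonical section of a smooth prime Fano threefold $V$ of genus $12$ with $H^0(T_V)=0$.*

*Proof.* A general such $V$ has finite automorphism group and $b_3=0$. The map $(V,S)\mapsto S$ to $\mathcal F_{22}$ is open on pairs where $S$ has at most nodes ([2] for smooth $S$, and [11, theorem 1.2] in general). So it suffices to show that a general Lefschetz pencil meets the irreducible Noether–Lefschetz divisor of discriminant $\Delta$.

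Let $a_\Delta\ge0$ be the intersection number of the pencil with $\sum u^\perp$, summed over all $u\in L_{22}^\vee$ of square $-\Delta/22$. The pencil has $\lambda$-degree $1$ and $66$ nodal members, so $a_{44}\ge66$. By [3, 18], the series
$$G=-1+\sum_\Delta a_\Delta q^{\Delta/44}$$
is the sum of the components of a modular form of weight $21/2$ for the Weil representation of $\langle22\rangle$. The exponents determine the components up to the sign of the class, so we identify the form with $G$.

We first show that $a_\Delta=0$ for $\Delta<44$. The vectors
$$l=(0,0,0,0,1,1,2,4),\qquad l'=\tfrac12(1,1,1,1,1,1,1,9)$$
of $E_8$ have square $22$, and each is orthogonal to $21$ pairs of roots. The corresponding quasi-pullbacks of Borcherds' form $\Phi_{12}$ are holomorphic forms of weight $33$ for $L_{22}$ [4]. The form for $l$ vanishes on the root hyperplanes, and on the Heegner divisors of the positive discriminants $(x,l)^2-22(x^2-2)$ with $x\in E_8$. The same holds for $l'$.

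These discriminants include all eleven values below $44$. Indeed, $(x,l)$ takes the values $1,\dots,6$ for $x^2=2$, the values $7,8$ for $x^2=4$, and $10,11$ for $x^2=6$, while $(x,l')=9$ occurs for $x^2=4$. The nodal members already account for all $33$ zeros of either form on the pencil. Hence these eleven numbers $a_\Delta$ vanish.

This determines $G$: the difference of two such forms, divided by $\eta^{24}$, is holomorphic of negative weight.

To write $G$ down, let $\partial=q\frac{d}{dq}-\frac k{12}E_2$ be the Serre derivative in weight $k$. Let $\vartheta=1+56q^{3/4}+126q+\cdots$ be the theta series of $E_7^\vee$, and put
$$\vartheta^*=-\tfrac{24}7\,\partial\vartheta,\qquad\theta_k=\sum_{\alpha\in\mathbb Z[(1+\sqrt{-11})/2]}\alpha^{k-1}q^{|\alpha|^2/11}.$$
The sum of $E_7$ and the positive even binary lattice of determinant $11$ has the discriminant form of $\langle22\rangle$. So the right-hand side of
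$$\begin{aligned}18\,G={}&\vartheta\,\Bigl(\tfrac{693}8E_4\,\partial\theta_1-\tfrac{121}{32}E_6\theta_1+\tfrac{17}5E_4\theta_3-\tfrac{11}{40}\theta_7\Bigr)\\&+\vartheta^*\Bigl(-7E_4\theta_1+\tfrac{49}{88}\theta_5-\tfrac{81}2\,\partial\theta_3\Bigr)\end{aligned}$$
is a form of the right type. It equals $-18+O(q)$, which proves the identity. Expanding further gives $G=-1+66q+88q^{45/44}+\cdots$, with
$$\begin{gathered}a_{100}=219912,\qquad a_{108}=457468,\qquad a_{121}=675024,\\a_{125}=1832952,\qquad a_{144}=7052650,\qquad a_{165}=12831192.\end{gathered}$$
All six are positive. Imprimitive vectors do not contribute to them, since $\Delta/4<44$. □

**Theorem 3.4.** *For $\Delta$ in table 1, every admissible form for $N_\Delta^\perp$ has slope at least $\sigma(\Delta)$.*

*Proof.* Apply proposition 3.1 to $A=C+(A-C)$ on the threefold of lemma 3.3. Both classes are effective by Riemann–Roch, and the Kodaira–Spencer map is injective. We have $g=13-A\cdot C+C^2$, so $n+g+2=\sigma(\Delta)$. □

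## 4 The moduli space of polarised K3 surfaces: vanishing orders

### 4.1 Inequalities between vanishing orders

As in [21], let $P_{\Delta,\delta}\subset\mathcal F_{2d}$ be the irreducible Noether–Lefschetz divisor of discriminant $\Delta$ and coset $\pm\delta\in\mathbb Z/2d\mathbb Z$. Its Picard lattice $N$ has quadratic form
$$dx^2+\delta xy+\frac{\delta^2-\Delta}{4d}\,y^2 .$$
It is the image of $v^\perp$, where $v\in L_{2d}^\vee$ is primitive of class $\delta$ and square $-\Delta/2d$.

Let $F$ be an admissible form for $L_{2d}$ of slope $s$, with relative order $o(\Delta,\delta)$ along $v^\perp$. If $v^\perp$ is not a root hyperplane, lemma 2.2 gives
$$s\ \ge\ \frac{211}{2\sqrt{2d}}\Bigl(1+\epsilon\cdot o(\Delta,\delta)\,(\Delta/4d)^{19/2}\Bigr),\tag{1}$$
where $\epsilon=1$ if $\delta=-\delta$, and $\epsilon=2$ otherwise.

We now do the same for the quasi-pullback $F_v$ to $T=L_{2d}\cap v^\perp$, where $|D_T|=\Delta$. We say that a divisor $P(\gamma,j/\Delta)$ on $\mathcal D_T$ has *index* $j$. Divisors of different index have no common component. By lemma 2.2, a divisor of index $j$ has degree at least
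$$e(j)=263\,j^9\,\Delta^{-19/2}.$$

**Lemma 4.1.** *The divisor $\frac1m\operatorname{div}F_v$ is at least the sum of the following:*

(i) *half a divisor of index $\Delta$ and, if $\Delta>d$, a divisor of index $\Delta-d$;*

(ii) *$o(\Delta',\delta')$ times a divisor of index $j=(\Delta\Delta'-b^2)/4d$, for each $P_{\Delta',\delta'}$ with $0<\delta'<d$ and each $b\equiv\delta\delta'\pmod{2d}$ with $j>0$.*

*Proof.* Since $(v,L_{2d})=\mathbb Z$, the vectors $v'$ of class $\delta'$ with $(v,v')=-b/2d$ form a coset of $T$. Orthogonal projection identifies it with a coset in $T^\vee$. The projection $u$ has square $-2j/\Delta$ exactly when $v'^2=-\Delta'/2d$. If $u$ is primitive, then so is $v'$.

The hyperplanes $v'^\perp$ are distinct, so their contributions to $\operatorname{div}F_v$ add up, even where their restrictions coincide. This gives (ii). The roots with $b=0$, taken up to sign, and those with $b=2d$ give (i). □

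**Lemma 4.2.** *In each case of table 2 and for each listed $j$, there are $\nu$ divisors of index $j$, reduced and without common components, along which $F_v$ has relative order at least $\sigma_j-s-o(\Delta,\delta)$.*

Table 2: Divisors of elliptic K3 surfaces.

| $\Delta$ | cases | $j$ | $\nu$ |
|---|---|---|---|
| 137 | all $d$ | 121, 109 | 1 |
| 148 | $d=44,47$ | 121, 99 | 1 |
| 157 | $d=47$ | 121, 99 | 1 |
| 136 | $d=30,47$ | 121 | 2 |
| 136 | $d=45$ | 109, 99 | 2 |
| 124 | $d=45$ | 99 | 2 |
| 144 | $d=45$, $\delta=12$ | 99 | 4 |

*Proof.* We first show that a lattice in the genus of $N$ has a primitive vector $x$ of square $-2j$. For $\Delta=144$, the form $45x^2+12xy$ takes the value $-99$ at $(1,-12)$.

In the other cases the form of $N$ is primitive, $j$ is prime to $\Delta$, and $\Delta$ is a square modulo $4j$. So there is a primitive form of discriminant $\Delta$ with first coefficient $-j$. For $\Delta=137,148,157$ there is only one genus of primitive forms. For $\Delta=136$ and $124$ there are two, distinguished by the quadratic character modulo $17$ and $31$ respectively. In each case $d$ and $-j$ have the same character.

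As $T$ depends only on the genus, we may assume that $N$ has a basis $x,y$ with $x^2=-2j$. Adjoin a vector $f$ with $f^2=f\cdot x=0$ and $f\cdot y=1$. This embeds $N$ primitively in $N'\cong U\oplus\langle-2j\rangle$. The lattice $N'$ defines a divisor $P(\gamma,j/\Delta)$, which is reduced because $4j/\Delta\notin\mathbb Z$. Lemma 2.4 and theorem 3.2 give the bound for the relative order along it. They give the same bound for every class in the $\mathrm O(D_T)$-orbit of $\gamma$.

It remains to find $\nu$ pairs $\pm\gamma$ in this orbit. Write $\gamma_p$ for the $p$-part of $\gamma$.

For $\Delta=136$, the denominator of $j/\Delta$ shows that $2\gamma_2\ne0$ and $\gamma_{17}\ne0$. Changing the sign of $\gamma_{17}$ gives a second pair.

For $\Delta=124$, the number $-31$ is a 2-adic square. So the 2-part of $D_T$ is an orthogonal sum of two isometric groups of order $2$. The element $\gamma_2$ generates one of them, and exchanging them gives a second pair.

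For $\Delta=144$ we have $j/\Delta=11/16$, so $2\gamma_2\ne0$ and $\gamma_3$ is isotropic. The 3-part of $D_T$ is a hyperbolic plane over $\mathbb F_3$. We have $\gamma_3\ne0$, since the discriminant group of $N'$ is cyclic. The four nonzero isotropic vectors of the plane form one orbit, which gives four pairs. □

Write $o=o(\Delta,\delta)$. The form $F_v$ has slope $s+o$, so the two lemmas give
$$s+o\ \ge\ \tfrac12e(\Delta)+e(\Delta-d)+\sum o(\Delta',\delta')\,e(j)+\nu\sum e(j)\,(\sigma_j-s-o).\tag{2}$$
The first sum comes from lemma 4.1 and the second from lemma 4.2. We may select any of the terms, provided that no index used in the last sum is used elsewhere. We may also round the numbers $e(j)$ down, since actual vanishing orders are non-negative.

**Remark 4.3.** Suppose that $\mathcal F_{2d}$ is not uniruled. Lemma 2.5 gives admissible forms with slopes tending to $19$, and their relative orders along any fixed divisor are bounded. Passing to a subsequence, we get limits $o(\Delta,\delta)\ge0$ that satisfy (1) and (2) with $s=19$. By lemma 2.4 and theorem 3.4, they also satisfy
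$$o(\Delta,\delta)\ge\sigma(\Delta)-19\quad\text{whenever } N\cong N_\Delta.\tag{3}$$
In each case below we show that these inequalities are inconsistent.

### 4.2 Application to the Kodaira dimension of $\mathcal F_{2d}$

We start with the lower degrees, where one Noether–Lefschetz divisor is enough.

**Theorem 4.4.** *If $d\le39$ or $d=41$, then $\mathcal F_{2d}$ is uniruled.*

*Proof.* For $d\le15$ we have $211/(2\sqrt{2d})>19$, which contradicts (1). This is Peterson's argument.

Next, table 3 lists primitive vectors of square $2d$ in the lattices $N_\Delta$. Each gives a divisor in $\mathcal F_{2d}$ to which (3) applies.

Table 3: Polarisations in $N_\Delta$.

| $\Delta$ | vector | $d$ |
|---|---|---|
| 108 | $A+iC$, $i=1,2,3$ | 18, 23, 26 |
| 125 | $A+iC$, $i=1,2,4$ | 19, 25, 31 |
| 144 | $A+iC$, $i=1,\dots,5$ | 20, 27, 32, 35, 36 |
| 165 | $A+iC$, $i=1,2,4,5$ | 21, 29, 39, 41 |
| 121 | $A+iC$, $i=1,2$ | 22, 33 |
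| 100 | $2A-C$ | 24 |

Except for $d=33,36$ we have $\Delta>4d$, and (1) gives $19\ge211/\sqrt{2d}>23$. For $d=36$ the divisor is that of the roots. Its relative order is at least $2$, which gives the same contradiction. For $d=33$, (1) gives $19\ge12.9\,(1+3\cdot0.43)$, which is false.

For $d=16,17,28$, use $P_{137,\delta}$ with $\delta=3,1,5$. Inequality (2) gives $19+o\ge11.23+10.21(1-o)$, so $o\ge0.21$. For $d=30$, use $P_{136,4}$. We get $19+o\ge11.27+15.74(1-o)$, so $o\ge0.47$. In all four cases the right-hand side of (1) exceeds $40$.

For $d=34,37,38$, use $P_{137,\delta}$ with $\delta=1,27,17$. Lemma 4.1(ii), applied with $(\Delta',\delta')=(\Delta,\delta)$ and $b=1,-11,-15$, gives the indices $138,126,122$. Hence
$$19+o\ \ge\ 11.23+1.20+7.91\,o+10.21(1-o),$$
so $o\ge1.1$. Now (1) gives $19\ge12.1+9\,o\ge22$, a contradiction. □

**Theorem 4.5.** *If $d\in\{44,45,47\}$, then $\mathcal F_{2d}$ is uniruled.*

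*Proof.* We apply (2) with the terms listed in table 4. We always include the first two terms of (2), except that we omit $e(\Delta-d)$ in the row $d=45$, $\Delta=144$, where $\Delta-d=99$. Each $e(j)$, and $\frac12e(\Delta)$, is rounded down to two decimals.

Table 4: The terms used in (2).

| $d$ | $(\Delta,\delta)$ | lemma 4.2: $j$ | lemma 4.1(ii): $(\Delta',\delta')$ and $j$ |
|---|---|---|---|
| 44 | (137,29) | 121, 109 | (121,11): 77, 88; (137,29): 93, 98; (137,37): 105 |
| 44 | (148,18) | 121 | (121,11): 99; (137,29): 115; (137,37): 101, 107; (148,18): 120; (148,26): 120 |
| 45 | (136,26) | 109, 99 | (136,26): 91, 92; (136,44): 80; (124,22): 75, 88; (124,32): 91; (144,12): 96; (144,42): 108 |
| 45 | (124,22) | 99 | (136,26): 75, 88; (136,44): 91; (124,22): 79; (124,32): 84; (144,42): 96 |
| 45 | (144,12) | 99 | (136,26): 96; (136,44): 75, 108; (124,32): 75, 96; (144,12): 108; (144,42): 108 |
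| 47 | (136,18) | 121 | (144,12): 100 |
| 47 | (148,30) | 121, 99 | (144,12): 112; (108,22): 85; (136,18): 104; (148,30): 101, 108 |
| 47 | (157,43) | 121, 99 | (144,12): 108, 109; (108,22): 90; (136,18): 111; (148,30): 120; (157,43): 110, 126 |

*The case $d=44$.* Multiplication by $23$ is an isometric involution of $\mathbb Z/88\mathbb Z$. Lift it to $\iota\in\mathrm O^+(L_{88})$ and replace $F$ by $F\cdot\iota^*F$, which is admissible of the same slope. We may then put
$$x=o(137,29)=o(137,37),\qquad y=o(148,18)=o(148,26).$$
The lattice of $P_{121,11}$ is $N_{121}$, so $o(121,11)\ge3$ by (3). The first row of table 4 reads
$$19+x\ge11.23+0.68+3(0.12+0.41)+(0.68+1.10+2.05)x+(7.34+2.87)(1-x).$$
After collecting terms, the two rows give
$$\begin{aligned}19&\ge23.71-7.38x,\\19&\ge16.93+4.08x+2.02y.\end{aligned}$$
The first forces $x\ge0.63$. The right-hand side of the second is then at least $19.5$, a contradiction.

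*The case $d=45$.* We symmetrise in the same way, using multiplication by $19$ on $\mathbb Z/90\mathbb Z$, and put
$$\begin{gathered}x=o(136,26)=o(136,44),\qquad y=o(124,22)=o(124,32),\\z=o(144,12)=o(144,42).\end{gathered}$$
The three rows give
$$\begin{aligned}19&\ge23.17-8.27x+1.14y+3.81z,\\19&\ge24.64+2.77x-6.12y+2.35z,\\19&\ge16.95+2.27x+0.63y-0.72z.\end{aligned}$$
Adding them with weights $8$, $4$ and $25$, we find
$$703\ge707.67+1.67x+0.39y+21.88z,$$
which is impossible for $x,y,z\ge0$.

*The case $d=47$.* The forms $47x^2+12xy$ and $47x^2+22xy+2y^2$ take the value $11$ at $(1,-3)$ and $(1,-2)$ respectively. An even rank 2 lattice with a primitive vector of square $22$ is determined by its discriminant. So these lattices are $N_{144}$ and $N_{108}$, and (3) gives $o(144,12)\ge2$ and $o(108,22)\ge4$.

Put $x=o(136,18)$, $y=o(148,30)$ and $z=o(157,43)$. The three rows give
$$\begin{aligned}19&\ge30.32-16.74x,\\19&\ge20.21+0.90x-3.14y,\\19&\ge17.57+0.92x+1.86y+0.40z.\end{aligned}$$
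The first two force $x\ge0.67$ and $y\ge0.57$. The right-hand side of the third then exceeds $19.2$, a contradiction. □

**Theorem 4.6.** *The following are equivalent:*

1. *$\mathcal F_{2d}$ is uniruled;*
2. *$\kappa(\mathcal F_{2d})=-\infty$;*
3. *$d\le39$ or $d\in\{41,44,45,47\}$.*

*Proof.* A uniruled variety has Kodaira dimension $-\infty$, so the first statement implies the second. The second implies the third by the theorem of [10] recalled in the introduction. The third implies the first by theorems 4.4 and 4.5. □
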